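\documentclass[a4paper,11pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ds}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\BBM}{\mathrm{BBM}}
\newcommand{\BMCP}{\mathrm{BMCP}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BCD}{\mathrm{BCD}}
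\newcommand{\CD}{\mathrm{CD}}

\title{\textbf{The Barycentric Brunn--Minkowski Inequality\\ Characterizes RCD Spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Riemannian curvature-dimension condition is equivalent to an inequality between volumes of sets. A proper geodesic metric measure space is $\RCD(0,N)$ if and only if
$\mm(Z)^{1/N}\ge\sum_i\lambda_i\mm(A_i)^{1/N}$
for all finite families of compact sets $A_i$ and weights $\lambda_i$, where $Z$ is the set of all barycenters of points $x_i\in A_i$. With distortion coefficients, the same holds for $\RCD(K,N)$. The inequality involves no optimal coupling, entropy or Sobolev space, and we assume neither smoothness nor non-branching.

The special case in which all sets but one are points already forces the space to be rectifiable, of constant dimension and essentially non-branching. The two main ingredients are a counting argument for the differentials of distance functions, which gives rectifiability, and a perturbation by point masses, which turns the inequality for sets into a pointwise inequality for Jacobians.
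\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

The Brunn--Minkowski inequality is one of the most elementary consequences of a lower Ricci curvature bound. It estimates from below the volume of the set of intermediate points between two given sets. On Riemannian manifolds it is due to Cordero-Erausquin--McCann--Schmuckenschl\"ager \cite{CMS}. On metric measure spaces it follows from the condition $\CD(K,N)$ of Lott--Villani and Sturm \cite{LV,Sturm}, which is formulated along optimal transports.

All finite-dimensional normed spaces satisfy both the inequality and the $\CD$ condition \cite[p.~926]{Villani}. The class $\RCD(K,N)$ of Ambrosio--Gigli--Savar\'e and Gigli \cite{AGS,Gigli} removes the non-Euclidean norms by a second axiom, the quadraticity of the Cheeger energy. Wasserstein barycenters \cite{AC,KP} allow one to merge the two axioms. Han--Liu--Zhu \cite{HLZ} introduced the condition $\BCD$, a Jensen inequality for the entropy at Wasserstein barycenters, and verified it on $\RCD$ spaces. Han--Liu proved that a finite-dimensional normed space satisfying $\BCD(0,\infty)$ is Euclidean \cite{HL1}, and later that $\BCD(K,N)$ is equivalent to $\RCD(K,N)$ \cite{HL2}.

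\medskip
This paper asks whether optimal transport and entropy can be removed as well: can one recognize an $\RCD$ space from the volumes of sets of barycenters? We show that one can.

Throughout, $(X,\ds)$ is a proper geodesic space with more than one point, $\mm$ is a Radon measure with full support, $K\in\R$ and $1<N<\infty$. \emph{Weights} are positive numbers $\lambda_1,\dots,\lambda_k$ with sum one. The \emph{barycenter set} of nonempty compact sets $A_1,\dots,A_k$ is the compact set
\[
Z:=\Big\{z\in X:\ z\text{ minimizes }\sum_i\lambda_i\ds^2(\cdot,x_i)\text{ for some }(x_1,\dots,x_k)\in A_1\times\dots\times A_k\Big\}.
\]
Let $s$ solve $s''+\frac KNs=0$ with $s(0)=0$ and $s'(0)=1$. For $r=(r_1,\dots,r_k)$ put
\begin{equation}\label{eq:sigma}
\sigma_i(\lambda,r):=\frac{\lambda_i\,r_i/s(r_i)}{\sum_j\lambda_j\,r_js'(r_j)/s(r_j)},
\end{equation}
extended by continuity to vanishing radii. Let $R_K:=\infty$ if $K\le0$ and $R_K:=\frac12\sqrt{N/K}$ if $K>0$.

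\begin{definition}[Barycentric Brunn--Minkowski inequality]\label{def:bbm}
The space satisfies $\BBM(K,N)$ if, for all weights and all nonempty compact sets $A_1,\dots,A_k$ contained in a common ball of radius less than $R_K$,
\begin{equation}\label{eq:bbm}
\mm(Z)^{1/N}\ge\min_r\sum_{i=1}^k\sigma_i(\lambda,r)\,\mm(A_i)^{1/N}.
\end{equation}
Here $r_i$ ranges between the minimum and the maximum of $\ds$ on $Z\times A_i$.

The space has the barycentric measure contraction property $\BMCP(K,N)$ if
$\mm(Z)^{1/N}\ge\min_r\sigma_1(\lambda,r)\,\mm(A_1)^{1/N}$
for all such families in which $A_2,\dots,A_k$ are points.
\end{definition}

For $K=0$, inequality \eqref{eq:bbm} reads
\[
\mm(Z)^{1/N}\ge\sum_i\lambda_i\,\mm(A_i)^{1/N}.
\]
This is the multi-marginal Brunn--Minkowski inequality that Han--Liu--Zhu deduced from $\BCD(0,N)$ \cite[Proposition~6.8]{HLZ}. The coefficients \eqref{eq:sigma} are those of their condition $\BCD(K,N)$, and they also proposed to study a barycentric variant of measure contraction. Our main result is the converse of their implication.

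\begin{theorem}[Characterization by volumes]\label{thm:main}
The space $(X,\ds,\mm)$ satisfies $\BBM(K,N)$ if and only if it is an $\RCD(K,N)$ space.
\end{theorem}

Since $\BCD(K,N)$ implies $\BBM(K,N)$ in a few lines (Lemma~\ref{lem:easy}), the theorem contains the implication $\BCD(K,N)\Rightarrow\RCD(K,N)$ of \cite{HL2} for proper spaces. The new difficulty is that $Z$ consists of the barycenters of \emph{all} tuples, whereas the entropy inequality concerns optimally coupled tuples only. In general $Z$ is much larger than the support of a Wasserstein barycenter, and it is not clear at the outset that \eqref{eq:bbm} implies any $\CD$ condition.

The same difficulty arises for two sets. Magnabosco--Portinale--Rossi derived $\CD(K,N)$ from the Brunn--Minkowski inequality on smooth weighted Riemannian manifolds \cite{MPR1}. On essentially non-branching spaces they derived it from a stronger inequality, in which only optimally coupled pairs contribute \cite{MPR2}. In Theorem~\ref{thm:main} neither a smooth structure nor a coupling is given. The required regularity comes from the point masses in the inequality.

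\begin{theorem}[Structure under barycentric contraction]\label{thm:structure}
Assume $\BMCP(K,N)$. Then $X$ is essentially non-branching, and there is an integer $n\ge1$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Up to an $\mm$-null set, $X$ is a countable union of bi-Lipschitz images of subsets of $\R^n$, and $\mm\ll\mathcal H^n$.
\item At $\mm$-almost every point the measured tangent is unique. It is $\R^n$ with a strictly convex norm and a Lebesgue measure.
\end{enumerate}
\end{theorem}

This fails for the usual measure contraction property, since the Heisenberg group satisfies $\mathrm{MCP}(0,5)$ \cite{Juillet}. Rectifiability under $\mathrm{MCP}(K,N)$ is known when the upper $N$-density is finite, by a theorem of S.~Li \cite{LiS}. For $\RCD(K,N)$ spaces, rectifiability and constancy of the dimension are theorems of Mondino--Naber \cite{MN} and Bru\`e--Semola \cite{BS}. The proof of Theorem~\ref{thm:structure} uses no heat flow, Bochner inequality or splitting theorem.

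The class $\BMCP(K,N)$ is closed under pointed measured Gromov--Hausdorff convergence (Lemma~\ref{lem:easy}), and every smooth strongly convex norm satisfies $\BMCP(0,N)$ for large $N$ (Remark~\ref{rem:finsler}). So it is a stable, non-Riemannian class of essentially non-branching spaces, of the kind asked for by Ambrosio \cite[Section~9]{Ambrosio}. Such classes were constructed in \cite{HL2} under a smallness condition on an entropy error.

Our arguments need $N<\infty$, and they use a number of point masses that grows with the dimension. We make no claim about the logarithmic inequality corresponding to $N=\infty$, or about families of only three sets.

\subsection*{Proof strategy}
There are two stages. The first uses only $\BMCP(K,N)$.

\medskip\noindent\textit{The counting method.}
Barycentric contraction is an Alexandrov--Bakelman--Pucci estimate for positive combinations of squared distances. We use it as in the sliding paraboloid arguments of Cabr\'e and Savin \cite{Cabre,Savin}, to show that squared distances have quadratic lower bounds almost everywhere in an $n$-dimensional Cheeger chart. Fix a typical point $z$. An extra point mass at $z$ then shows that the points $y$ for which the differential of $\ds^2(\cdot,y)$ at $z$ lies in a given $r$-ball of $\R^n$ have measure at most $C\mm(B_{Cr}(z))$, within a fixed set of positive measure. Counting the balls gives $\mm(B_r(z))\ge cr^n$. Rectifiability follows from a theorem of Bate--Li.

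\medskip\noindent\textit{The point-mass perturbation method.}
Consider transport maps calibrated by potentials with zero sum. If the cost is twice differentiable along their graphs, we test \eqref{eq:bbm} on images of small ellipsoids and obtain a sharp inequality for the Jacobians. The graphs are null sets in $X\times X$, so this differentiability is not automatic. We obtain it for one map at a time, by adding point masses with small generic weights. Two maps then give the curvature-dimension condition, and the four rank-one maps of \cite{HL1} give the parallelogram law on tangents.

\subsection*{Organization}
Section~\ref{sec:prelim} introduces potentials and calibrated families, and states the results we quote. Section~\ref{sec:structure} develops the structure theory under $\BMCP(K,N)$. Section~\ref{sec:jacobian} proves the Jacobian inequality and ends with the proofs of both theorems.

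\section{Preliminaries}\label{sec:prelim}

\subsection{Squared distances and contact sets}

Balls $B_r(x)$ are closed. We write
\[
c_y(z)=c(z,y):=\tfrac12\ds^2(z,y),\qquad
|\nabla f|(z):=\limsup_{z'\to z}\frac{|f(z')-f(z)|}{\ds(z,z')}.
\]
Thus $|\nabla c_y|=\ds(\cdot,y)$. A \emph{minimum point} is always a global minimum point on $X$. The sets to which we apply Fubini's theorem are Borel or analytic.

Let $R:=\min\{1,R_K/2\}$, and fix a ball $\Omega=B_R(o)$ with interior $\Omega^\circ$. For $\Lambda>0$, let $\cK_\Lambda$ be the class of functions $f:X\to\R$ that are pointwise infima of functions
\begin{equation}\label{eq:elementary}
b+\sum_{j=1}^la_jc_{w_j},\qquad b\in\R,\quad w_j\in\Omega,\quad a_j\ge0,\quad\sum_ja_j\le\Lambda.
\end{equation}
Put $\cK:=\bigcup_\Lambda\cK_\Lambda$. Then $t\cK_\Lambda=\cK_{t\Lambda}$ and $\cK_\Lambda+\cK_{\Lambda'}\subset\cK_{\Lambda+\Lambda'}$. Each $f\in\cK_\Lambda$ is $3\Lambda$-Lipschitz on $B_{2R}(o)$, and on this ball it is a uniform limit of finite minima of functions \eqref{eq:elementary}.

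Let $f\in\cK_\Lambda$ and $y\in\Omega$. Comparison with the values at $o$ and at $y$ shows that $f+c_y$ has minimum points, and that each minimum point $z$ satisfies
\begin{equation}\label{eq:displacement}
z\in B_{2R}(o),\qquad\ds(y,z)\le6\Lambda.
\end{equation}
For $Z\subset X$ we define
\[
T_f(Z):=\{y\in\Omega:\ f+c_y\text{ has a minimum point in }Z\}.
\]

\subsection{Calibrated families}

The next definition is a local form of the zero-sum calibrations of \cite{CE,HL1}.

\begin{definition}\label{def:calibrated}
A calibrated family on a Borel set $E\subset\Omega^\circ$ consists of weights $\lambda_i$ and Borel maps $S_i:E\to\Omega$, $1\le i\le k$, called branches, with two properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $\psi_i:X\to\R$ such that every $z\in E$ is a minimum point of $\sum_i\lambda_i\psi_i$ and of each function $c_{S_i(z)}-\psi_i$.
\item Either $S_i$ is constant, in which case we put $J_i:=0$, or $S_i$ is injective and there is a Borel function $0<J_i<\infty$ with $\mm(S_i(Z))=\int_ZJ_i\dd\mm$ for all Borel $Z\subset E$.
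\end{enumerate}
\end{definition}

We may always assume $\psi_i\in\cK_1$. Indeed, the function
\begin{equation}\label{eq:envelope}
\inf_{z\in E}\big[c_{S_i(z)}-c_{S_i(z)}(z)+\psi_i(z)\big]
\end{equation}
lies above $\psi_i$, agrees with it on $E$, and can replace it in (i).

Optimal transport gives calibrations with two branches. Let $\Gamma\subset X\times X$ be compact and $c$-cyclically monotone. Let $\cG_\Gamma$ be the compact set of constant-speed minimizing geodesics $\gamma:[0,1]\to X$ with $(\gamma_0,\gamma_1)\in\Gamma$, and write $e_t(\gamma):=\gamma_t$.

\begin{lemma}\label{lem:two-point}
Let $0\le t_0<t_1\le1$ and $t=\lambda_0t_0+\lambda_1t_1$, where $\lambda_0,\lambda_1$ are weights. There are $\psi_0,\psi_1$ such that, for every $\gamma\in\cG_\Gamma$, the point $\gamma_t$ minimizes $\lambda_0\psi_0+\lambda_1\psi_1$ and both functions $c_{\gamma_{t_i}}-\psi_i$.
\end{lemma}

\begin{proof}
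The pairs $(\gamma_{t_0},\gamma_{t_1})$ form a compact $c$-cyclically monotone set. So there are potentials with $a(x)+b(y)\le\lambda_0\lambda_1c(x,y)$ and equality on these pairs \cite[Chapters~5 and~7]{Villani}. Put
\[
\lambda_0\psi_0:=\inf_\gamma\big[\lambda_0c_{\gamma_{t_0}}-a(\gamma_{t_0})\big],\qquad
\lambda_1\psi_1:=\inf_\gamma\big[\lambda_1c_{\gamma_{t_1}}-b(\gamma_{t_1})\big].
\]
The sum is nonnegative because $\lambda_0c_x+\lambda_1c_y\ge\lambda_0\lambda_1c(x,y)$. At $\gamma_t$, the two competitors indexed by $\gamma$ add up to zero, so both attain the infimum.
\end{proof}

\subsection{Differentiability and rectifiability}\label{subsec:quoted}

Suppose that $\mm$ is doubling and that a weak $(1,1)$-Poincar\'e inequality holds, both on balls of small radius. We use the following results.

\begin{enumerate}[label=\textup{(\Alph*)}]
\item \emph{Cheeger} \cite{Cheeger}. Almost all of $X$ is covered by countably many Borel sets $E$, each with a Lipschitz map $\varphi$ to some $\R^n$, such that every Lipschitz $f$ has at almost every $z\in E$ a unique differential $\D f(z)\in\R^n$:
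\[
f(z')=f(z)+\D f(z)\cdot(\varphi(z')-\varphi(z))+o(\ds(z,z')).
\]
We call $(E,\varphi)$ a Cheeger chart. The formula $\|q\|_{*,z}:=|\nabla(q\cdot\varphi)|(z)$ defines a norm for almost every $z\in E$. The function $|\nabla f|=\|\D f\|_*$ is the minimal weak upper gradient of $f$, and $W^{1,2}$ is reflexive. In particular, the ascending and descending slopes of $f$, which are upper gradients, both equal $|\nabla f|$ almost everywhere.

\item \emph{De Philippis--Marchese--Rindler} \cite{DMR}. In a Cheeger chart, $\varphi_\#(\mm|_E)\ll\cL^n$.

\item \emph{Bate--Li} \cite[Theorem~1.2]{BL}. Suppose that the lower and upper limits of $r^{-n}\mm(B_r(z))$ as $r\downarrow0$ are positive and finite almost everywhere in an $n$-dimensional Cheeger chart $E$. Then $\mm|_E\ll\mathcal H^n$, and almost all of $E$ is covered by countably many Lipschitz images of subsets of $\R^n$.

\item \emph{Kirchheim} \cite{Kirchheim}. Such parametrizations can be chosen bi-Lipschitz. A bi-Lipschitz map from a subset of $\R^n$ to a metric space is metrically differentiable almost everywhere, and its metric differential is a norm.
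\end{enumerate}

\subsection{Necessity and stability}

\begin{lemma}\label{lem:easy}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $\RCD(K,N)$ space satisfies $\BBM(K,N)$.
\item If $X_j$ satisfies $\BBM(K_j,N)$, $K_j\to K$, and $X_j\to X$ in the pointed measured Gromov--Hausdorff sense, then $X$ satisfies $\BBM(K,N)$. The same holds for $\BMCP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_i^\varepsilon$ be the closed $\varepsilon$-neighbourhood of $A_i$, and let $Z^\varepsilon$ be the corresponding barycenter set. Limits of barycenters are barycenters, so the compact sets $Z^\varepsilon$ decrease to $Z$.

(i) Let $\mu_i$ be the normalized restriction of $\mm$ to $A_i^\varepsilon$, and let $U_N:=\exp(-\operatorname{Ent}_\mm/N)$. By \cite[Theorem~1.5]{HLZ} the space satisfies $\BCD(K,N)$. That is, some Wasserstein barycenter $\bar\mu$ satisfies
\[
U_N(\bar\mu)\ge\sum_i\sigma_i(\lambda,r)\,U_N(\mu_i),\qquad r_i=W_2(\bar\mu,\mu_i).
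\]
Glue optimal plans from $\bar\mu$ to the $\mu_i$. By minimality of $\bar\mu$, the first point of almost every resulting tuple is a barycenter of the others. Hence $\bar\mu$ is concentrated on $Z^\varepsilon$, the radii $r_i$ are admissible for these sets, and $U_N(\bar\mu)\le\mm(Z^\varepsilon)^{1/N}$. Since $U_N(\mu_i)=\mm(A_i^\varepsilon)^{1/N}$, it remains to let $\varepsilon\downarrow0$.

(ii) Realize the convergence in a common proper space, and let $A_i^j$ be the set of points of $X_j$ within distance $\varepsilon$ of $A_i$. Then $\liminf_j\mm_j(A_i^j)\ge\mm(A_i)$. The barycenter sets $Z^j$ are uniformly bounded and accumulate only on $Z^\varepsilon$, so $\limsup_j\mm_j(Z^j)\le\mm(Z^\varepsilon)$. Let $j\to\infty$ and then $\varepsilon\downarrow0$. For $\BMCP$, approximate the points $A_2,\dots,A_k$ by points.
\end{proof}

\begin{remark}\label{rem:finsler}
Let $h=\frac12\|\cdot\|^2$ be half the square of a norm on $\R^n$, $n\ge2$. Suppose that $\D h$ and $\D h^*$ are Lipschitz, and let $L\ge1$ be the product of their Euclidean Lipschitz constants. If $f$ is as in \eqref{eq:elementary} and $z$ minimizes $f+c_y$, then $y=z+\D h^*(\D f(z))$. This map of $z$ has Lipschitz constant at most $1+L\Lambda\le(1+\Lambda)^L$. Hence the normed space satisfies $\BMCP(0,nL)$.
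\end{remark}

\section{Rectifiability from barycentric contraction}\label{sec:structure}

In this section we assume $\BMCP(K,N)$.

\subsection{The contact estimate}

\begin{lemma}[Contact estimate]\label{lem:contact}
There is $C=C(K,N)$ such that
\[
\mm(T_f(Z))\le(1+C\Lambda)^N\mm(Z)
\]
for every $f\in\cK_\Lambda$ and every Borel set $Z\subset\Omega$.
\end{lemma}

\begin{proof}
For compact $A\subset\Omega$, let $M_f(A)$ be the compact set of all minimum points of the functions $f+c_y$ with $y\in A$. We first show that
\begin{equation}\label{eq:weak-contact}
\mm(A)\le(1+C\Lambda)^N\mm(M_f(A))\qquad\text{if }\diam A\le13\Lambda.
\end{equation}
If $f$ has the form \eqref{eq:elementary}, then $M_f(A)$ is the barycenter set of $A$ and the points $w_j$, with weights proportional to $1$ and $a_j$. Let $r_1$ and $\rho_j$ be admissible radii. By \eqref{eq:displacement} they are at most $3R$, and $r_1\le19\Lambda$. Therefore
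\[
\frac1{\sigma_1}=s'(r_1)+\frac{s(r_1)}{r_1}\sum_ja_j\frac{\rho_js'(\rho_j)}{s(\rho_j)}\le1+C\Lambda,
\]
which gives \eqref{eq:weak-contact}.

Next let $f=\min_\alpha F_\alpha$ be a finite minimum of such functions, with $\mm(\{F_\alpha=F_\beta\})=0$ for $\alpha\ne\beta$. The compact sets
\[
A_\alpha:=\{y\in A:\min(F_\alpha+c_y)=\min(f+c_y)\}
\]
cover $A$, and $M_{F_\alpha}(A_\alpha)\subset M_f(A)\cap\{f=F_\alpha\}$. Summing over $\alpha$ gives \eqref{eq:weak-contact}. The condition on $\{F_\alpha=F_\beta\}$ can be achieved by arbitrarily small changes of the additive constants. So a general $f$ is a uniform limit on $B_{2R}(o)$ of such functions $f_l$. Every neighbourhood of $M_f(A)$ eventually contains $M_{f_l}(A)$, and \eqref{eq:weak-contact} follows.

Now let $Z\subset\Omega$ be compact with $\diam Z\le\Lambda$. Then $A:=T_f(Z)$ is compact and $\diam A\le13\Lambda$. The function
\[
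g:=f+\Lambda\min_{w\in Z}c_w\in\cK_{2\Lambda}
\]
satisfies $M_g(A)\subset Z$. Applying \eqref{eq:weak-contact} to $g$ proves the lemma for this $Z$. The estimate extends to relatively open sets of small diameter by exhaustion, to Borel sets of small diameter by outer regularity, and to all Borel sets by partition.
\end{proof}

The penalization in the last step is a version, for sets, of the extra atom used in \cite[Section~2.2]{HL2} to select a prescribed barycenter.

The minimum points of $\Lambda c_w+c_y$ are the points at time $1/(1+\Lambda)$ on geodesics from $w$ to $y$. Since the center of $\Omega$ is arbitrary, Lemma~\ref{lem:contact} gives
\begin{equation}\label{eq:doubling}
\mm(B_{(1+\Lambda)r}(w))\le(1+C\Lambda)^N\mm(B_r(w))\qquad\text{if }(1+\Lambda)r\le R.
\end{equation}
It also gives the Poincar\'e inequality, by the argument of \cite{vR}. Choose measurably geodesics $\gamma^{xy}$ between the points of a ball $B$ of radius $r\le R/2$. For $t\ge\frac12$, the map $y\mapsto\gamma^{xy}_t$ pushes $\mm|_B$ to a measure at most $C\mm|_{2B}$. For $t\le\frac12$ the same is true of $x\mapsto\gamma^{xy}_t$. Hence every upper gradient $g$ of a function $u$ satisfies
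\[
\int_B\int_B|u(x)-u(y)|\dd\mm\dd\mm\le Cr\,\mm(B)\int_{2B}g\dd\mm.
\]
Thus the results of Section~\ref{subsec:quoted} apply. Moreover $\mm$ has no atoms, and all Cheeger charts have dimension at least one.

If $z$ minimizes $tf+c_y$, then the descending slope of $tf$ at $z$ is at most $\ds(y,z)$. Moving from $z$ towards $y$ shows that the ascending slope is at least $\ds(y,z)$. So, for $z$ outside a null set depending only on $f$,
\begin{equation}\label{eq:slope}
z\text{ minimizes }tf+c_y,\ t>0\quad\Longrightarrow\quad\ds(y,z)=t|\nabla f|(z).
\end{equation}

The next lemma follows the overlap arguments of \cite{CH,RS}.

\begin{lemma}[Uniqueness of transport geodesics]\label{lem:unique}
Let $\Gamma$ be compact and $c$-cyclically monotone. For each $a\in[0,1]$ and almost every $z\in X$, at most one $\gamma\in\cG_\Gamma$ has $\gamma_a=z$. Moreover, if $\cG\subset\cG_\Gamma$ is compact and $\mm(e_t\cG)=0$ for some $t\in(0,1)$, then $\mm(e_0\cG)=0$.
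\end{lemma}

\begin{proof}
Let $h>0$ be so small that geodesics of $\cG_\Gamma$ travel at most $R/2$ in time $h$. Let $u,t,t'\in[0,1]$, with $t$ strictly between $u$ and $t'$ and $|t-u|\le|t'-t|=h$. Consider the geodesics with $\gamma_t\in B_{R/2}(o)$. By Lemma~\ref{lem:two-point}, and the replacement \eqref{eq:envelope} with the infimum over these geodesics, there is $f\in\cK_{|t-u|/h}$ such that $\gamma_t$ minimizes $f+c_{\gamma_u}$ for each of them. Partitioning $e_t\cG$ into small sets, we obtain from Lemma~\ref{lem:contact}
\begin{equation}\label{eq:compression}
\mm(e_u\cG)\le\big(1+C|t-u|/h\big)^N\mm(e_t\cG)
\end{equation}
for every compact $\cG\subset\cG_\Gamma$. Iterating this proves the last assertion. It also shows that $t\mapsto\mm(e_t\cG)$ is continuous on $(0,1)$ and lower semicontinuous at $0$ and $1$. This function is upper semicontinuous by compactness, hence continuous on $[0,1]$.

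Suppose that uniqueness fails on a set of positive measure. Then there are $\tau\in(0,1)$ and disjoint balls $B^1,B^2$ such that the sets $\cG_i:=\{\gamma\in\cG_\Gamma:\gamma_\tau\in B^i\}$ satisfy $\mm(e_a\cG_1\cap e_a\cG_2)>0$. By symmetry, assume $a<\tau$. The function
\[
t\mapsto\mm(e_t\cG_1\cap e_t\cG_2)=\mm(e_t\cG_1)+\mm(e_t\cG_2)-\mm(e_t(\cG_1\cup\cG_2))
\]
is continuous, so it has a first zero $t_*$ in $(a,\tau]$. For $a<t<t_*$, put $O:=e_t\cG_1\cap e_t\cG_2$ and $\cG_i':=\cG_i\cap e_t^{-1}(O)$. By \eqref{eq:compression}, as $t\uparrow t_*$, each set $e_{t_*}\cG_i'$ has measure at least $(1-o(1))\mm(O)$, while their union has measure at most $(1+o(1))\mm(O)$. This is impossible, because their intersection is null and $\mm(O)>0$.
\end{proof}

\subsection{Quadratic lower bounds}

\begin{lemma}[Behaviour near a minimum]\label{lem:minimum}
Let $z$ be a minimum point of $G\in\cK_\Lambda$, and suppose that $2r\le R$ and $B_{2r}(z)\subset\Omega$.
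\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mm\big(B_{2r}(z)\cap\{G\le G(z)+r^2\}\big)\ge(1+C\Lambda)^{-N}\mm(B_r(z))$.
\item For every $\delta>0$ there is $M=M(\delta,\Lambda,K,N)$ such that
\[
\mm\big(B_r(z)\cap\{|\nabla G|>Mr\}\big)\le\delta\,\mm(B_r(z)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in B_r(z)$ and $t>0$. A minimum point $z'$ of $tG+c_x$ satisfies
\[
t\big(G(z')-G(z)\big)+c_x(z')\le c_x(z)\le r^2/2.
\]
In particular $\ds(x,z')\le r$. Taking $t=1$ and applying Lemma~\ref{lem:contact} proves (i).

For (ii), let $0<\eta<1$ and $t_j:=\eta^j$. Constants may now depend on $\Lambda$. The sets
\[
Z_j:=B_{2r}(z)\cap\{\eta r<t_j|\nabla G|\le r\}
\]
are disjoint, so $\mm(Z_j)\le\eta\,\mm(B_{2r}(z))$ for some $1\le j\le\lceil1/\eta\rceil$. Then $T_{t_jG}(Z_j)$ has measure at most $C\eta\,\mm(B_r(z))$. By \eqref{eq:slope} and Lemma~\ref{lem:contact}, for almost every other $x\in B_r(z)$ the minimum points $z'$ of $t_jG+c_x$ satisfy $\ds(x,z')=t_j|\nabla G|(z')\le\eta r$. They therefore lie in
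\[
W:=B_{(1+\eta)r}(z)\cap\{|\nabla G|\le r/t_j\}.
\]
Since $t_jG\in\cK_{\eta\Lambda}$, Lemma~\ref{lem:contact} gives $\mm(W)\ge(1-C\eta)\mm(B_r(z))$. Together with \eqref{eq:doubling}, this yields $\mm(B_r(z)\setminus W)\le C\eta\,\mm(B_r(z))$. Choose $\eta$ with $C\eta\le\delta$.
\end{proof}

For a measurable function $g$ we write $g=O_z(r)$ if
\[
\lim_{M\to\infty}\limsup_{r\downarrow0}\frac{\mm(B_r(z)\cap\{|g|>Mr\})}{\mm(B_r(z))}=0.
\]
This property is preserved by finite sums and by changes on a set of density zero at $z$.

\begin{lemma}[Touching from below]\label{lem:touch}
Let $f\in\cK$. Almost all of $\Omega^\circ$ is covered by countably many compact sets $P$, for each of which there is $f^-\in\cK$ with $f^-\ge-f$ on $X$ and $f^-=-f$ on $P$. Moreover,
\[
|\nabla f|-|\nabla f|(z)=O_z(r)\qquad\text{for almost every }z\in\Omega^\circ.
\]
\end{lemma}

\begin{proof}
Let $P_t$ be the compact set of minimum points of the functions $tf+c_x$, $x\in\Omega$. Let $A\subset\Omega^\circ$ be compact. By \eqref{eq:displacement} and Lemma~\ref{lem:contact}, for small $t$ the part of $P_t$ within distance $Ct$ of $A$ has measure at least $(1-Ct)\mm(A)$. Hence $\mm(A\setminus P_t)\to0$, and the sets $P_{1/j}$ cover almost all of $\Omega^\circ$. For $P=P_t$, take
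\[
f^-:=\inf_{(z,x)}\big[t^{-1}(c_x-c_x(z))-f(z)\big],
\]
where the infimum is over the pairs for which $z$ minimizes $G:=tf+c_x$.

For such a pair, $\big|t|\nabla f|-\ds(\cdot,x)\big|\le|\nabla G|$. If $z\in\Omega^\circ$, then $|\nabla G|=O_z(r)$ by Lemma~\ref{lem:minimum}(ii). The last assertion now follows from \eqref{eq:slope}.
\end{proof}

We next choose coordinates. Let $(w_j)$ be dense in $\Omega$. On $\Omega$, an $L$-Lipschitz function $g$ is the uniform limit of the $L$-Lipschitz functions $\min_{j\le l}(g(w_j)+L\ds(\cdot,w_j))$. Their differentials lie almost everywhere in the span of the $\D c_{w_j}$. By reflexivity and Mazur's lemma, the same is true of $\D g$ in $\Omega^\circ$. So almost all of $\Omega^\circ$ is covered by countably many compact Cheeger charts $E\subset\Omega^\circ$ of the form
\[
\varphi=(\varphi_1,\dots,\varphi_n)=(c_{w_1},\dots,c_{w_n}),
\]
after relabelling the points. By Lusin's theorem and Lemma~\ref{lem:touch}, we may assume that $\|\cdot\|_{*,z}$ is continuous in $z\in E$, and that $-\varphi_j$ agrees on $E$ with some $\varphi_j^-\in\cK$. For $q\in\R^n$ put
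\[
\Phi_q:=\sum_j\big(\max\{q_j,0\}\,\varphi_j^-+\max\{-q_j,0\}\,\varphi_j\big)\in\cK_{C(1+|q|)}.
\]
Then $\Phi_q=-q\cdot\varphi$ on $E$, and $\Phi_q-\Phi_{q'}$ is $C|q-q'|$-Lipschitz on $B_{2R}(o)$.

\begin{proposition}[Quadratic lower bound]\label{prop:taylor}
Let $f\in\cK$. For almost every $z\in E$ there is $L>0$ such that $z$ is a minimum point of $f+\Phi_{\D f(z)}+Lc_z$.
\end{proposition}

\begin{proof}
\emph{Step 1: Oscillation of the differential.}
For each $q$ we have $|\nabla(f+\Phi_q)|=\|\D f-q\|_*$ almost everywhere on $E$. By Lemma~\ref{lem:touch} and Fubini's theorem, almost every $z\in E$ is a density point of $E$ at which, with $p:=\D f(z)$,
\begin{equation}\label{eq:good-q}
\|\D f-q\|_*-\|p-q\|_{*,z}=O_z(r)\qquad\text{for almost every }q\in\R^n.
\end{equation}
Fix such a $z$. We need this relation at the particular value $q=p$, and we obtain it from the homogeneity of the norm.

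Choose a finite set $\Xi\subset\R^n$ with two properties. First, \eqref{eq:good-q} holds for $q=p+\xi$ and $q=p+2\xi$ whenever $\xi\in\Xi$. Second, for $z'\in E$ near $z$, every unit vector of $\|\cdot\|_{*,z'}$ is within distance $\frac14$ of $\Xi$ in that norm. With $u:=p-\D f$, the first property gives
\begin{equation}\label{eq:ray}
\|2\xi+2u\|_*-\|2\xi+u\|_*=O_z(r)\qquad\text{for every }\xi\in\Xi.
\end{equation}
At a point $z'\in E$ near $z$ where $u\ne0$, put $e:=u/\|u\|_*$ and take $\xi\in\Xi$ with $\|\xi-e\|_*\le\frac14$. Let $v$ be a functional of norm one with $v(2\xi+u)=\|2\xi+u\|_*$. Since $2\xi+u=(2+\|u\|_*)e+2(\xi-e)$, we have $v(e)\ge\frac12$. Thus the left-hand side of \eqref{eq:ray} is at least $v(u)\ge\frac12\|u\|_*$. As $\Xi$ is finite, $\|u\|_*=O_z(r)$. In other words,
\begin{equation}\label{eq:small-slope}
|\nabla F|=O_z(r),\qquad F:=f+\Phi_p.
\end{equation}

\medskip\noindent\emph{Step 2: The pointwise bound.}
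Suppose that no $L$ works. For all small $t>0$, the function $G:=tF+c_z\in\cK_2$ then has a minimum point $z_t\ne z$, and $r_t:=\ds(z,z_t)\to0$ by \eqref{eq:displacement}. Let $M$ be the constant of Lemma~\ref{lem:minimum}(ii) for $\delta=\frac12$ and $\Lambda=2$, and put $\eta:=1/(2M+2)$. On at least half of $B_{\eta r_t}(z_t)$,
\[
t|\nabla F|\ge\ds(\cdot,z)-|\nabla G|\ge(1-\eta)r_t-M\eta r_t=r_t/2.
\]
By doubling, $|\nabla F|\ge r_t/(2t)$ on a fixed proportion of $B_{2r_t}(z)$. As $t\downarrow0$, this contradicts \eqref{eq:small-slope}.
\end{proof}

\subsection{Counting differentials}

\begin{proposition}[Density bounds]\label{prop:density}
For almost every $z\in E$,
\[
0<\liminf_{r\downarrow0}r^{-n}\mm(B_r(z))\le\limsup_{r\downarrow0}r^{-n}\mm(B_r(z))<\infty.
\]
\end{proposition}

\begin{proof}
The upper bound follows from (B) and the Lebesgue differentiation theorem, because $\varphi$ is Lipschitz and almost every point of $E$ is a density point.

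By Fubini's theorem, for almost every $z\in E$ the conclusion of Proposition~\ref{prop:taylor} holds at $z$ for $f=c_y$ and almost every $y\in\Omega$. Fix such a $z$ and put $p(y):=\D c_y(z)$. There are $L>0$ and a set $Y\subset\Omega$ of positive measure such that, for $y\in Y$, we have $|p(y)|\le L$ and $z$ minimizes $c_y+\Phi_{p(y)}+Lc_z$.

Let $|q|\le L$, and let $y\in Y$ satisfy $|p(y)-q|\le r$. If $z'$ minimizes $c_y+\Phi_q+(L+1)c_z$, then the two minimality conditions give
\[
c_z(z')\le(\Phi_{p(y)}-\Phi_q)(z')-(\Phi_{p(y)}-\Phi_q)(z)\le Cr\,\ds(z,z').
\]
Hence $z'\in B_{2Cr}(z)$. Apply Lemma~\ref{lem:contact} to $\Phi_q+(L+1)c_z$. For small $r$ we obtain
\[
\mm(\{y\in Y:|p(y)-q|\le r\})\le C'\mm(B_{2Cr}(z)),
\]
with constants independent of $q$ and $r$. The set $\{|q|\le L\}$ is covered by $O(r^{-n})$ balls of radius $r$. By doubling, $\mm(Y)\le C''r^{-n}\mm(B_r(z))$.
\end{proof}

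By (C) and (D), almost all of $E$ is covered by bi-Lipschitz images $g(V)$ of sets $V\subset\R^n$. A Lipschitz extension of $g^{-1}$ is differentiable with respect to $\varphi$ almost everywhere. So, for almost every $z\in g(V)$, we have $\ds(z,z')\le C_z|\varphi(z')-\varphi(z)|$ for all $z'\in g(V)$ near $z$. After a further decomposition we may therefore assume that
\[
\varphi|_E\text{ is bi-Lipschitz},\qquad\varphi_\#(\mm|_E)=\theta\cL^n|_{\varphi(E)},\qquad C^{-1}\le\theta\le C.
\]
From now on, \emph{chart} means a compact Cheeger chart with all the properties arranged so far.

By (D), doubling and the Lebesgue differentiation theorem, almost every $z\in E$ is \emph{regular} in the following sense. Let $\|\cdot\|_z$ be the norm dual to $\|\cdot\|_{*,z}$, and let $\theta_z:=\theta(\varphi(z))$. The maps $(\varphi-\varphi(z))/r$ realize the pointed measured Gromov--Hausdorff convergence
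\begin{equation}\label{eq:tangent}
(X,r^{-1}\ds,r^{-n}\mm,z)\longrightarrow(\R^n,\|\cdot\|_z,\theta_z\cL^n,0).
\end{equation}
In addition, for every bounded Borel set $W\subset\R^n$,
\begin{equation}\label{eq:regular}
\begin{gathered}
\mm(B_r(z)\setminus E)=o(r^n),\\
\mm(\{z'\in E:\varphi(z')-\varphi(z)\in rW\})=\big(\theta_z\cL^n(W)+o(1)\big)r^n.
\end{gathered}
\end{equation}

We say that $f$ is \emph{twice differentiable} at a regular point $z$ if there are $p\in\R^n$ and a symmetric matrix $H$ such that, with $v:=\varphi(z')-\varphi(z)$ and $H[v]:=v\cdot Hv$,
\begin{equation}\label{eq:expansion}
f(z')=f(z)+p\cdot v+\tfrac12H[v]+o(\ds^2(z,z'))
\end{equation}
as $z'\to z$ outside a set of density zero at $z$. By \eqref{eq:regular}, $p$ and $H$ are unique.

\begin{lemma}[Second-order expansions]\label{lem:second}
Let $f\in\cK$ and let $E$ be a chart. There are increasing Borel sets $E_L$ covering almost all of $E$, and symmetric matrices $\D^2f(z)$, with the following property. For almost every $z\in E_L$, as $z'\to z$ in $E_L$, expansion \eqref{eq:expansion} holds with $p=\D f(z)$ and $H=\D^2f(z)$, and
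\[
\D f(z')=\D f(z)+\D^2f(z)v+o(\ds(z,z')).
\]
In particular, $f$ is twice differentiable almost everywhere in $E$.
\end{lemma}

\begin{proof}
Let $E_L$ be the set of $z\in E$ such that $|\D f(z)|\le L$ and
\[
f(z')\ge f(z)+\D f(z)\cdot v-L|v|^2\qquad\text{for all }z'\in E.
\]
By Proposition~\ref{prop:taylor}, these sets cover almost all of $E$. The supremum over $z\in E_L$ of the corresponding paraboloids is a finite semiconvex function $u$ on $\R^n$. For $z\in E_L$ we have $u(\varphi(z))=f(z)$ and $\D f(z)\in\partial u(\varphi(z))$. Now apply Alexandrov's theorem, in the form that includes differentiability of the subdifferential \cite[Theorem~14.25]{Villani}.
\end{proof}

\section{The Jacobian inequality from BBM}\label{sec:jacobian}

Until the final subsection we assume $\BBM(K,N)$. This implies $\BMCP(K,N)$, so Section~\ref{sec:structure} is available.

\begin{proposition}[Jacobian inequality]\label{prop:jacobian}
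Let $(\lambda_i,S_i)$ be a calibrated family on $E$, and put $r_i(z):=\ds(z,S_i(z))$. Then
\begin{equation}\label{eq:jacobian}
\sum_i\sigma_i(\lambda,r(z))\,J_i(z)^{1/N}\le1\qquad\text{for almost every }z\in E.
\end{equation}
\end{proposition}

We may assume that $E$ lies in a chart $(E_0,\varphi)$ and that $\psi_i\in\cK_1$. Call a branch $S_i$ \emph{generic} if $c_{S_i(z)}$ is twice differentiable at $z$ for almost every $z\in E$. Constant branches are generic by Lemma~\ref{lem:second}.

\subsection{Generic branches}

As in the smooth arguments of \cite{CMS,KP}, the algebraic input is the concavity of $\det^{1/n}$ on positive semidefinite matrices. Small sets adapted to a linearized interpolation were used to test the two-set inequality in \cite{Juillet,MPR1}.

\begin{lemma}\label{lem:generic}
Inequality \eqref{eq:jacobian} holds if all branches are generic.
\end{lemma}

\begin{proof}
\emph{Step 1: Choice of the base point.}
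Let $p_i(z)$ and $H_i(z)$ be the coefficients in the expansion of $c_{S_i(z)}$ at $z$. The function $c_{S_i(z)}-\psi_i$ is minimal at $z$, and $\sum_i\lambda_i\psi_i$ is constant on $E$. Hence, almost everywhere on $E$,
\begin{equation}\label{eq:balance}
p_i=\D\psi_i,\qquad M_i:=H_i-\D^2\psi_i\ge0,\qquad\sum_i\lambda_i\D\psi_i=0,\qquad\sum_i\lambda_i\D^2\psi_i=0.
\end{equation}
By the theorems of Lusin and Egorov, we may assume that $E$ is compact, that \eqref{eq:balance} holds on $E$, and that $S_i,J_i,H_i$ are continuous there. We may also assume that, for each $\psi_i$, the set $E$ lies in one of the sets $E_L$ of Lemma~\ref{lem:second}. Finally, we may assume that the expansions of the costs are uniform. This means that for some $\omega(\rho)\to0$ and all $z\in E$, the remainder of $c_{S_i(z)}$ at $z$ has absolute value at most $\omega(\rho)\rho^2$ on $B_\rho(z)$, outside a set of measure $\omega(\rho)\rho^n$.

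Fix a regular point $z_0\in E$ that is a density point of $E$, and at which the expansions of Lemma~\ref{lem:second} hold for every $\psi_i$. Below, all matrices are evaluated at $z_0$, and $M:=\sum_i\lambda_iM_i$.

\medskip\noindent\emph{Step 2: The test sets.}
Fix $\varepsilon,\delta>0$, and let $\mathbb B$ be the closed Euclidean unit ball of $\R^n$. Define
\[
\alpha_i:=\det(M_i+\delta I)^{1/n},\qquad W_i:=\alpha_i(M_i+\delta I)^{-1}\mathbb B.
\]
Then $\cL^n(W_i)=\cL^n(\mathbb B)$ and $M_iW_i\subset\alpha_i\mathbb B$. For small $\rho>0$ put $\xi(z):=(\varphi(z)-\varphi(z_0))/\rho$ and
\[
A_i:=S_i\big(\{z\in E:\xi(z)\in W_i\}\big).
\]
These compact sets shrink to $S_i(z_0)$ as $\rho\downarrow0$. By \eqref{eq:regular},
\begin{equation}\label{eq:volume-A}
\mm(A_i)\ge\big(J_i(z_0)\,\theta_{z_0}\cL^n(\mathbb B)+o(1)\big)\rho^n.
\end{equation}
Let $Z$ be the barycenter set of $A_1,\dots,A_k,\{z_0\}$, with weights proportional to $\lambda_1,\dots,\lambda_k,\varepsilon$.

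\medskip\noindent\emph{Step 3: Location of all barycenters.}
Let $\bar z\in Z$. There are $z_i\in E$ with $\xi_i:=\xi(z_i)\in W_i$ such that $\bar z$ minimizes
\[
F:=\varepsilon c_{z_0}+\sum_i\lambda_iF_i,\qquad F_i:=c_{S_i(z_i)}-c_{S_i(z_i)}(z_i)+\psi_i(z_i)-\psi_i(z_0).
\]
The calibration gives $F_i\ge\psi_i-\psi_i(z_0)$, and hence
\begin{equation}\label{eq:coercive}
F\ge\varepsilon c_{z_0}\qquad\text{on }X.
\end{equation}
Expand $c_{S_i(z_i)}$ at $z_i$, and expand $\psi_i(z_i)$ and $p_i(z_i)=\D\psi_i(z_i)$ at $z_0$. This gives
\[
F_i=\rho\,\D\psi_i(z_0)\cdot\xi+\frac{\rho^2}2\Big(\D^2\psi_i[\xi]+M_i[\xi-\xi_i]\Big)+o(\rho^2).
\]
For each fixed $L$, this holds on $B_{L\rho}(z_0)$ outside a set of measure $o(\rho^n)$, and both error terms are uniform in $z_i$. By \eqref{eq:balance} and \eqref{eq:tangent} we obtain, in the same sense,
\begin{equation}\label{eq:model}
\rho^{-2}F=Q\circ\xi+o(1),\qquad Q(\zeta):=\frac\varepsilon2\|\zeta\|_{z_0}^2+\frac12\sum_i\lambda_iM_i[\zeta-\xi_i].
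\end{equation}
By \eqref{eq:regular}, there are non-exceptional points whose coordinates $\xi$ are within $o(1)$ of a minimum point of $Q$. Thus $\rho^{-2}F(\bar z)\le\min Q+o(1)$, and \eqref{eq:coercive} gives $\ds(\bar z,z_0)\le C\rho$.

The point $\bar z$ itself may be exceptional for \eqref{eq:model}. Fix $0<\eta<1$ and apply Lemma~\ref{lem:minimum}(i) to $F\in\cK_{1+\varepsilon}$. It gives a subset of $B_{2\eta\rho}(\bar z)$ on which $F\le F(\bar z)+\eta^2\rho^2$, and by doubling this subset has measure at least $c(\eta)\rho^n$. For small $\rho$ it therefore contains a non-exceptional point. Since $\varphi$ and $Q$ are locally Lipschitz,
\[
Q(\xi(\bar z))\le\min Q+C\eta+o(1).
\]
Let $W$ be the compact set of all minimum points of the functions $Q$, as $\xi_i$ ranges over $W_i$. Since $\eta$ is arbitrary, compactness shows that the distance from $\xi(\bar z)$ to $W$ tends to zero, uniformly in $\bar z\in Z$. By \eqref{eq:regular},
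\begin{equation}\label{eq:volume-Z}
\mm(Z)\le\big(\theta_{z_0}\cL^n(W)+o(1)\big)\rho^n.
\end{equation}

\medskip\noindent\emph{Step 4: The volume of $W$.}
Up to an additive constant,
\[
Q(\zeta)=\frac\varepsilon2\|\zeta\|_{z_0}^2+\frac12M[\zeta]-b\cdot\zeta,\qquad b:=\sum_i\lambda_iM_i\xi_i.
\]
By concavity of $\det^{1/n}$,
\[
|b|\le\sum_i\lambda_i\alpha_i\le\alpha:=\det(M+\delta I)^{1/n}.
\]
Suppose that $M$ is invertible. Since the squared norm is convex, minimum points $\zeta,\zeta'$ for $b,b'$ satisfy $M[\zeta-\zeta']\le(b-b')\cdot(\zeta-\zeta')$. So the map $M^{-1/2}b\mapsto M^{1/2}\zeta$ is $1$-Lipschitz, and
\[
\cL^n(W)\le\frac{\alpha^n}{\det M}\,\cL^n(\mathbb B).
\]
If $M$ is singular, then $\alpha\to0$ as $\delta\downarrow0$, and the inequality $Q(\zeta)\le Q(0)$ gives $|\zeta|\le C\alpha/\varepsilon$ on $W$, with $C$ depending only on the norm. In both cases
\[
\limsup_{\delta\downarrow0}\cL^n(W)\le\cL^n(\mathbb B).
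\]

Insert \eqref{eq:volume-A} and \eqref{eq:volume-Z} into \eqref{eq:bbm}. As $\rho\downarrow0$, the admissible radii converge to $r_1(z_0),\dots,r_k(z_0),0$. Letting $\rho$, then $\delta$, then $\varepsilon$ tend to zero proves \eqref{eq:jacobian} at $z_0$.
\end{proof}

\subsection{The point-mass perturbation}

The next lemma is a form of Jensen's lemma from the theory of viscosity solutions \cite[Lemma~A.3]{CIL}. Recall that $\varphi_j=c_{w_j}$. Adding $q\cdot\varphi$ with $q_j>0$ thus amounts to adding point masses at the $w_j$.

\begin{lemma}\label{lem:jensen}
Let $f\in\cK$. For almost every $q\in(0,1)^n$ and almost every $y\in\Omega$, the function $c_y$ is twice differentiable at every minimum point of $f+q\cdot\varphi+c_y$ that lies in $E_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contact}, for each $q$ and almost every $y$, all minimum points in $E_0$ are regular. By Fubini's theorem it is enough to fix $y$ and prove the assertion at regular minimum points for almost every $q$.

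The function $w(q):=\min(f+q\cdot\varphi+c_y)$ is concave. Let $q$ be a point where $w$ is twice differentiable in the sense of Alexandrov, and suppose that a regular point $z\in E_0$ minimizes $G:=f+q\cdot\varphi+c_y$. Then $\D w(q)=\varphi(z)$. We claim that $\D^2w(q)$ is invertible. If $e$ is a unit vector in its kernel, then for all $z'\in X$
\[
G(z')+t\,e\cdot\varphi(z')\ge w(q+te)=G(z)+t\,e\cdot\varphi(z)+o(t^2).
\]
Fix $L>0$ and take $t=\pm Lr$. For small $r$, the set $B_{2r}(z)\cap\{G\le G(z)+r^2\}$ then lies in the slab
\[
\{|e\cdot(\varphi-\varphi(z))|\le2r/L\}.
\]
By \eqref{eq:regular}, its measure is at most $(C/L+o(1))r^n$. For large $L$ this contradicts Lemma~\ref{lem:minimum}(i), and the claim follows.

By Lemma~\ref{lem:second}, the set $\mathcal N\subset E_0$ where $c_y$ is not twice differentiable is $\mm$-null. So $\varphi(\mathcal N)$ is Lebesgue null. By the area formula, the set of $q$ such that $\D^2w(q)$ is invertible and $\D w(q)\in\varphi(\mathcal N)$ is null. This proves the lemma.
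\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:jacobian}]
We argue by induction on the number of branches that are not generic, for all calibrated families on Borel subsets of $E_0$ simultaneously. Lemma~\ref{lem:generic} starts the induction. Suppose that $S_1$ is not generic. Then $S_1$ is not constant, so $J_1>0$.

\medskip\noindent\emph{Step 1: Replacing one branch.}
Put
\[
f:=\lambda_1^{-1}\sum_{i\ge2}\lambda_i\psi_i,\qquad f_q:=f+q\cdot\varphi,\qquad q\in[0,1)^n.
\]
These functions belong to a fixed class $\cK_\Lambda$, and every $z\in E$ minimizes $f+c_{S_1(z)}$. The pairs $(z,y)$ such that $y\in\Omega$ and $z$ minimizes $f_q+c_y$ form a compact $c$-cyclically monotone set. By Lemma~\ref{lem:unique}, almost every $y\in\Omega$ has a unique minimum point $z_q(y)$, and almost every $z$ is a minimum point for at most one $y$. By Lemma~\ref{lem:contact},
\begin{equation}\label{eq:bounded-density}
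\big((z_q)_\#(\mm|_\Omega)\big)\big|_\Omega=J^q\mm|_\Omega,\qquad J^q\le C,
\end{equation}
with $C$ independent of $q$. It follows that $z_q$ has a Borel inverse $S^q$ on a set $E^q$ of full measure in $E\cap\{J^q>0\}$, and that $\mm(S^q(Z))=\int_ZJ^q\dd\mm$ for Borel $Z\subset E^q$.

On $E^q$ consider the branches $S^q,S_2,\dots,S_k$, together with the constant branches $w_1,\dots,w_n$. Give them weights proportional to
\[
\lambda_1,\ \lambda_2,\dots,\lambda_k,\ \lambda_1q_1,\dots,\lambda_1q_n,\qquad q\in(0,1)^n.
\]
This family is calibrated by $-f_q,\psi_2,\dots,\psi_k,\varphi_1,\dots,\varphi_n$, whose weighted sum vanishes identically. By Lemma~\ref{lem:jensen}, $S^q$ is generic for almost every $q$. Choose a sequence of such $q$ tending to zero. The induction hypothesis applies to each of the new families.

\medskip\noindent\emph{Step 2: Passing to the limit.}
By \eqref{eq:slope}, almost everywhere on $E^q$,
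\[
|\ds(z,S^q(z))-r_1(z)|=\big||\nabla f_q|(z)-|\nabla f|(z)\big|\le C|q|.
\]
The branches $S_2,\dots,S_k$ do not depend on $q$, and the added weights tend to zero. Hence the inequalities \eqref{eq:jacobian} for the new families give, almost everywhere on $E$,
\begin{equation}\label{eq:Theta}
\limsup_{q\to0}J^q\le\Theta:=\max\Bigg\{0,\ \frac{1-\sum_{i\ge2}\sigma_i(\lambda,r)J_i^{1/N}}{\sigma_1(\lambda,r)}\Bigg\}^N.
\end{equation}

Let $A\subset E$ be compact, and let $U\subset\Omega^\circ$ be an open neighbourhood of $A$. For almost every $y\in S_1(A)$, the unique minimum point of $f+c_y$ lies in $A$. For such $y$ we have $z_q(y)\in U$ when $q$ is small. By Fatou's lemma, \eqref{eq:bounded-density} and \eqref{eq:Theta},
\[
\int_AJ_1\dd\mm=\mm(S_1(A))\le\liminf_{q\to0}\int_UJ^q\dd\mm\le\int_A\Theta\dd\mm+C\mm(U\setminus A).
\]
Let $U$ shrink to $A$. Since $A$ is arbitrary, $0<J_1\le\Theta$ almost everywhere on $E$. This is \eqref{eq:jacobian}.
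\end{proof}

\subsection*{Proofs of the structure theorem and the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Here we assume only $\BMCP(K,N)$. The support of an optimal coupling is an increasing union of compact $c$-cyclically monotone sets. By Lemma~\ref{lem:unique}, an optimal dynamical plan with absolutely continuous first marginal is concentrated on a set where $e_0$ is injective. So $X$ is essentially non-branching.

Section~\ref{sec:structure} covers almost all of $X$ by countably many charts, and gives the tangents \eqref{eq:tangent}. The rescaled spaces in \eqref{eq:tangent} satisfy $\BMCP(r^2K,N)$. By Lemma~\ref{lem:easy}, the tangents satisfy $\BMCP(0,N)$. Suppose that the unit sphere of a tangent contains a nontrivial segment $I$. A linear functional supporting the unit ball along $I$ is a Kantorovich potential for the pairs $(x,x+v)$ with $|x|\le1$ and $v\in I$. These pairs therefore form a $c$-cyclically monotone set, contrary to Lemma~\ref{lem:unique}. Hence the tangent norms are strictly convex.

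It remains to show that the dimension is constant. As in Colding--Naber \cite{CN}, we compare small balls along a geodesic. Let $w,y\in B_{R/4}(o)$, and suppose that some $g\in\cK$ satisfies $g\ge-c_w$ with equality at $y$. By Lemma~\ref{lem:touch}, this holds for almost every pair $(w,y)$. Let $z$ be the point at time $t\in(0,1)$ on a geodesic from $w$ to $y$, and put $\Lambda:=(1-t)/t$. Since $\min(\Lambda c_w+c_x)=(1-t)c_w(x)$,
\[
0\le\Lambda c_w(z)+c_x(z)-\min(\Lambda c_w+c_x)\le G(x):=\Lambda c_w(z)+c_z(x)+(1-t)g(x).
\]
Here $G\in\cK$ and $G(y)=0$. If $G(x)\le r^2$, then every minimum point $z'$ of $\Lambda c_w+c_z+c_x$ has $c_z(z')\le r^2$. Lemmas~\ref{lem:minimum}(i) and~\ref{lem:contact} give, for small $r$ and with constants independent of $r$,
\begin{equation}\label{eq:balls}
\mm(B_r(y))\le C\mm(\Omega\cap\{G\le r^2\})\le C'\mm(B_{2r}(z)).
\end{equation}

Suppose that charts of dimensions $n>n'$ both meet $B_{R/4}(o)$ in positive measure. Let $A\subset B_{R/4}(o)$ be a compact set of positive measure consisting of regular points of dimension $n$. Choose a regular point $y\in B_{R/4}(o)$ of dimension $n'$ such that \eqref{eq:balls} applies to almost every $w\in A$. For these $w$, it shows that $z\notin A$. On the other hand, $z$ lies in the $tR$-neighbourhood $A^t$ of $A$ and minimizes $\Lambda^{-1}c_y+c_w$. For $t\le\frac12$, Lemma~\ref{lem:contact} gives
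\[
\mm(A)\le C(K,N)\,\mm(A^t\setminus A).
\]
The right-hand side tends to zero with $t$, a contradiction. Thus the dimension is almost everywhere constant on each ball of radius $R/4$. Since $X$ is connected, it is almost everywhere constant on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One implication is Lemma~\ref{lem:easy}(i). Assume $\BBM(K,N)$.

\medskip\noindent\emph{Step 1: The curvature-dimension condition.}
Let $\pi$ be an optimal dynamical plan between compactly supported absolutely continuous measures. By Lemma~\ref{lem:unique}, each measure $(e_t)_\#\pi$ has a density $\rho_t$, and each $e_t$ is injective on a set of full $\pi$-measure. Put
\[
u(t):=\rho_t(\gamma_t)^{-1/N},\qquad\ell:=\ds(\gamma_0,\gamma_1).
\]
Let $t_0<t<t_1$ be so close that $(t_1-t_0)\ell\le R/2$ on the support of $\pi$. The maps $S_i:=e_{t_i}\circ e_t^{-1}$ have Jacobians $J_i(\gamma_t)=\rho_t(\gamma_t)/\rho_{t_i}(\gamma_{t_i})$. By Lemma~\ref{lem:two-point}, they form a calibrated family on the part of their domain in any ball of radius $R/4$. Proposition~\ref{prop:jacobian} and formula \eqref{eq:sigma} give, for $\pi$-almost every $\gamma$,
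\begin{equation}\label{eq:cd}
u(t)\ge\frac{s((t_1-t)\ell)}{s((t_1-t_0)\ell)}\,u(t_0)+\frac{s((t-t_0)\ell)}{s((t_1-t_0)\ell)}\,u(t_1).
\end{equation}
For $\ell=0$ the coefficients are understood as limits.

Given $t\in(0,1)$, choose a fine partition of $[0,1]$ containing $t$. Interpolate the values of $u$ at its nodes by solutions of $v''+\frac KN\ell^2v=0$. The interpolant is positive, and by \eqref{eq:cd} it satisfies $v''+\frac KN\ell^2v\le0$ in distributions on $(0,1)$. Sturm comparison gives $K\ell^2<N\pi^2$ and inequality \eqref{eq:cd} with $t_0=0$, $t_1=1$. On an essentially non-branching space, this pointwise inequality is equivalent to the reduced condition $\CD^*(K,N)$ \cite[Theorem~3.12]{EKS}.

\medskip\noindent\emph{Step 2: The parallelogram law.}
Let $(\R^n,\|\cdot\|)$ be the tangent at a regular point. By Lemma~\ref{lem:easy} it satisfies $\BBM(0,N)$, and we have seen that its norm is strictly convex. We apply Proposition~\ref{prop:jacobian} in this space to the polarization family of Han--Liu.

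Let $h^*:=\frac12\|\cdot\|_*^2$. Let $a$ be a covector and let $\alpha\in\R$ satisfy $\alpha\|a\|_*^2<1$. Define
\[
\psi(x):=\frac\alpha2a(x)^2,\qquad S(x):=x-\alpha\,a(x)\D h^*(a).
\]
By \cite[Lemmas~3.1 and~3.2]{HL1}, every $x$ minimizes $c_{S(x)}-\psi$, and $\det S=1-\alpha\|a\|_*^2$. For covectors $p,q$ and small $\varepsilon>0$, take
\[
(\alpha,a)=(\varepsilon,p+q),\quad(\varepsilon,p-q),\quad(-2\varepsilon,p),\quad(-2\varepsilon,q).
\]
The four potentials add up to zero. So the four maps $S_i$, with equal weights, form a calibrated family on a small ball around the origin. Proposition~\ref{prop:jacobian} gives $\sum_{i=1}^4(\det S_i)^{1/N}\le4$. The term of first order in $\varepsilon$ yields
\[
\|p+q\|_*^2+\|p-q\|_*^2\ge2\|p\|_*^2+2\|q\|_*^2.
\]
Replacing $(p,q)$ by $(p+q,p-q)$ gives the reverse inequality.

Thus $\|\cdot\|_{*,z}$ is Hilbertian for almost every $z\in X$. By (A), the functional $f\mapsto\int|\nabla f|^2\dd\mm$ is quadratic on Lipschitz functions with bounded support. Hence so is its relaxation, and the Cheeger energy is quadratic. Together with Step~1, this shows that $X$ is an $\RCD^*(K,N)$ space. By Cavalletti--Milman \cite{CM} and Z.~Li \cite{LiZ}, this condition is equivalent to $\RCD(K,N)$.
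\end{proof}

\end{document}
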